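\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cb}[1]{\|#1\|_{cb}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hull}{hull}
\title[Free Burnside groups are weakly amenable]{Free Burnside Groups of Large Odd Exponent are Weakly Amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Free Burnside groups of large odd exponent are non-amenable direct limits of hyperbolic groups.
Hyperbolic groups are weakly amenable, but such limits need not be.
We show that free Burnside groups of sufficiently large odd exponent are weakly amenable, with Cowling--Haagerup constant $1$.
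To do so we develop a notion of convexity in their Cayley graphs, and a method of extending an inner product across a relator without changing it on the short arcs of that relator.
\end{abstract}
\maketitle

\section{Introduction}

A discrete group is amenable when the constant function $1$ is a pointwise limit of finitely supported positive definite functions.
Weak amenability, which grew out of Haagerup's work on free groups \cite{Ha79,DH85} and was named by Cowling and Haagerup \cite{CH89}, asks only that the approximating functions have uniformly bounded cb-norms.
The best bound is the Cowling--Haagerup constant $\Lambda_{cb}(G)\ge1$.
It equals $1$ exactly when $C^*_r(G)$ has the completely contractive approximation property, and whenever it is finite the group is exact (see \cite[Chapter 12]{BO08}).

Most non-amenable examples come from geometry.
Groups acting properly on finite dimensional CAT(0) cube complexes have constant $1$, by Guentner and Higson \cite{GH10} and Mizuta \cite{Mi08}, and Ozawa \cite{Oz08} proved that hyperbolic groups are weakly amenable.
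Ozawa's theorem says little about direct limits of hyperbolic groups.
The constants of hyperbolic groups are unbounded \cite{CH89}, and Gromov \cite{Gr03} found limits which are not even exact.

The classical limits of this kind are the free Burnside groups
\[B(m,n)=\langle a_1,\dots,a_m\mid w^n=1\text{ for every word }w\rangle .\]
For $m\ge2$ and large odd $n$ they are infinite (Novikov and Adian \cite{NA68}) and non-amenable (Adian \cite{Ad82}).
Olshanskii and Osin \cite{OO14} showed that their reduced C$^*$-algebras are simple, and Cascioli \cite{Ca26} recently established selflessness.
The closest earlier results on approximation properties use walls.
Arzhantseva and Osajda \cite{AO15} proved that infinitely presented $C'(1/6)$ groups are a-T-menable.
Osajda \cite{Os18} proved that $B(m,kn)$ does not have property (T) when $B(m,n)$ is infinite and $k>1$.
We know of no earlier example of a non-amenable, weakly amenable group which satisfies a law.

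Our result is the following:
\begin{theorem*}
There is an $n_0$ such that, for every odd $n\ge n_0$ and every $m$, the group $B(m,n)$ is weakly amenable with Cowling--Haagerup constant $1$.
\end{theorem*}

We make no attempt to estimate $n_0$.
Section 2 gives background on multipliers and states what we use from Olshanskii's book \cite{Ol91}.
Section 3 studies convex subgraphs of the Cayley graph.
In Section 4 we glue inner products along convex subgraphs to obtain an invariant conditionally negative definite kernel $\ell$ which grows like a power of the word metric.
This already implies a-T-menability, but that is not enough: the group $(\mathbb Z/2)\wr\mathbb F_2$ is exact and a-T-menable \cite{CSV12} without being weakly amenable \cite{Oz12}.
In Section 5 we show that $e^{-z\ell}$ is completely bounded for $z$ in a wide sector, and deduce the theorem.
The use of a complex parameter follows Pytlik and Szwarc \cite{PS86} and \cite{GH10,Oz08}.

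\section{Background}
\subsection{Multipliers and weak amenability}

For a kernel $\phi:Y\times Y\to\mathbb C$, let $\cb{\phi}$ be the infimum of $\sup_x\|\alpha(x)\|\sup_y\|\beta(y)\|$ over all maps $\alpha,\beta$ into a Hilbert space with $\phi(x,y)=\ip{\alpha(x)}{\beta(y)}$.
This norm is the supremum of the norms of the restrictions to finite subsets of $Y$, so its balls are closed under pointwise limits.
The norm of a block diagonal kernel is the supremum of the norms of its blocks.

We identify a function $F$ on a group $G$ with the invariant kernel $F(y^{-1}x)$.
Then $\cb F$ is the cb-norm of $F$ as a multiplier of $C^*_r(G)$ \cite[Appendix D]{BO08}.
We have $\cb F\le\|F\|_1$, and $\cb F=F(e)$ when $F$ is positive definite.
The equality $\Lambda_{cb}(G)=1$ means that there are finitely supported functions $F_i\to1$ pointwise with $\cb{F_i}\to1$.

\subsection{Energies and inner products}

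For a set $A$, let $V(A)$ be the real span of the vectors $\delta_x-\delta_y$ with $x,y\in A$.
An \textit{energy} on a finite set $A$ is a non-negative quadratic form on $\mathbb R^A$ which vanishes exactly on the constants.
Since $V(A)$ is dual to $\mathbb R^A/\mathbb R$, energies on $A$ correspond to inner products on $V(A)$.

The \textit{trace} on $A$ of an energy $E$ on $W\supset A$ is the energy $g\mapsto\min\{E(h):h|_A=g\}$.
It corresponds to restricting the inner product from $V(W)$ to $V(A)$.

\subsection{Free Burnside groups}

Until the last proof, $m\ge2$ is finite, $n$ is large and odd, $G=B(m,n)$, and $X$ is the Cayley graph of $G$ with its word metric $d$.
We use the graded presentation of \cite[\S18, Theorem 19.1]{Ol91}, whose relators are the words $A^n$ with $A$ a \textit{period}.
A \textit{cell} is the subgraph $c$ of $X$ traced by a closed path labelled by a relator, and $|c|$ is the length of that relator.
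A conjugate of the period rotates $c$ by $|c|/n$.
To avoid confusion we call the $2$-cells of positive rank in a diagram \textit{faces}.

The theory in \cite{Ol91} depends on a sequence of small parameters, among them $\eps\gg\zeta\gg1/n$, each chosen small in terms of the preceding ones.
The presentation does not depend on these parameters, so for large $n$ we may use several choices at once.
Diagrams of minimal type are reduced, and reduced diagrams are A-maps \cite[Lemma 19.4]{Ol91}.
We need three facts about a reduced disc diagram $\Delta$.

\begin{itemize}
\item[(O1)] A section of the contour is \textit{smooth} if it is geodesic, if it runs along a face outside $\Delta$ in a larger reduced diagram, or if it runs along a cell and no face of $\Delta$ is compatible with it \cite[Lemmas 15.1 and 19.5]{Ol91}. A compatible face can be cut out; this changes the section by a full turn around its cell and lowers the type.
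\item[(O2)] Suppose the contour is $qt$ with $q$ smooth. Then $|q|\le2|t|$ \cite[Theorem 17.1]{Ol91}. If $\Delta$ has a face, then some face has a contiguity subdiagram to $t$ of degree at least $\eps$ \cite[Corollary 16.1 and Lemma 15.8]{Ol91}.
\item[(O3)] Suppose the contour is $p_1q_1p_2q_2$, where $q_1,q_2$ run along cells with periods $A,B$ and have no compatible faces. If $|p_1|,|p_2|<\zeta n\min(|A|,|B|)$, $|q_1|\ge2|A|$ and $|q_2|\ge\eps n|B|$, then $q_1$ and $q_2$ are compatible, and so run along the same cell \cite[Lemmas 19.1 and 19.2]{Ol91}.
\end{itemize}

Diagrams appear only in the proof of the next proposition.

\begin{proposition}\label{input}
There is an $\eps\in(0,1/10)$ such that the following hold for all large odd $n$.
\begin{enumerate}
\item[(i)] Every cell is an embedded cycle, and the distance between two of its vertices is at least half their distance along the cycle.
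\item[(ii)] Let $A\subset X$ be a connected subgraph which contains a cell $c$ whenever it contains an arc of $c$ of length at least $\eps|c|$. Then $A$ contains every geodesic between its vertices, and its intersection with every cell is connected or empty.
\end{enumerate}
Moreover, for each $\eta\in(0,1)$ there is an $\eta'>0$ such that for all large odd $n$:
\begin{enumerate}
\item[(iii)] If two vertices $z,z'$ of a cell $b$ satisfy $d(z,z')\ge\eta|b|$ and lie within $\eta'|b|$ of a cell $c\ne b$, then $d(z,z')\le3|c|/n$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), let $t$ be a geodesic between two positions on a cell.
Choose a reduced path $q$ along the cell between these positions, and a diagram with contour $qt$, so that the type is minimal.
Then $q$ is smooth by (O1), and $|q|\le2|t|$.

For (ii), first observe, as in \cite[Theorem 16.2]{Ol91}, that the contiguity subdiagram $\Gamma$ in (O2) may be taken to have no faces.
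Indeed, choose it with as few faces as possible.
The principal face of a bond defining $\Gamma$ would give a smaller choice, so the side arcs of $\Gamma$ have length zero.
If $\Gamma$ had a face, then (O1) and (O2) applied to $\Gamma$ would again give a smaller choice.

Now take two vertices of $A$.
Let $q$ be a given geodesic between them or, if they lie on a given cell, let $q$ range over the reduced paths along that cell which join them.
Let $t$ range over the paths in $A$ which close up $q$, and choose a diagram with contour $qt$ of minimal type.
If it had a face, then some face would map to a cell $c$ with an arc of length at least $\eps|c|$ in the image of $t$.
Then $c\subset A$, and moving $t$ across this face would lower the type.
So $t^{-1}$ is freely equal to $q$, and $q\subset A$.

For (iii), use a second choice of parameters in which $\eps\le\eta$, and put $\eta'=\zeta\eta/6$.
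Join $z,z'$ to $c$ by shortest paths $p_1,p_2$.
Since $|c|\ge2(\eta-2\eta')|b|\ge\eta|b|$, they are shorter than $\zeta\min(|b|,|c|)$.
Choose $q_1$ along $c$, $q_2$ along $b$, and a diagram with contour $p_1q_1p_2q_2$ of minimal type.
By (O3), $|q_1|<2|c|/n$.
Hence $d(z,z')\le2|c|/n+d(z,z')/3$.
\end{proof}

\section{The convexity structure}

Proposition \ref{input}(ii) shows that certain subgraphs of $X$ behave much like subtrees of a tree.
In this section we control the smallest such subgraphs around cells and geodesics.
Enlarging a subgraph by the relators of which it contains a long arc is a familiar device in small cancellation theory; see McCammond and Wise \cite{MW05}.
Here it must be done at infinitely many scales.

Fix $\eps$ as in Proposition \ref{input}, let $0<\tau\le\eps/1000$, and put
\[\theta=10^{-8}\tau,\qquad\sigma=n^{-1/3}.\]
We take $n$ large in terms of $\tau$.
The letter $C$ denotes constants depending only on $\tau$, and $o(1)$ denotes quantities which tend to zero as $n\to\infty$, uniformly in $m$ and in the cells involved.

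For a subgraph $A$ and a cell $b\not\subset A$, let $f_A(b)$ be the length of the longest arc of $b$ in $A$, divided by $|b|$.
Put $f_A(b)=0$ if $b\subset A$.
A connected subgraph $A$ is \textit{$\alpha$-convex} if $f_A<\alpha$, and \textit{convex} if it is $\eps$-convex.
By Proposition \ref{input}(ii), a convex set is an induced subgraph, and meets each cell that it does not contain in at most one arc.

\begin{lemma}\label{calculus}
\begin{enumerate}
\item[(i)] A non-empty intersection of convex sets $A_i$ is convex, with $f\le\sup f_{A_i}$.
\item[(ii)] If $A$ is a union of at most three convex sets $A_i$, then $f_A\le\sum f_{A_i}$, and each cell in $A$ lies in some $A_i$.
\item[(iii)] Suppose $\mathcal F$ is a family of convex subgraphs of $A$, and any two vertices of $A$ lie in a member of $\mathcal F$. Then $A$ is convex, and for each cell $b$ there is an $A'\in\mathcal F$ with $A\cap b=A'\cap b$.
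\end{enumerate}
\end{lemma}

\begin{proof}
In (i) the intersection contains the geodesics between its vertices, so it is connected.
For (ii), count edges.
For (iii), suppose $A$ contains an arc of $b$ of length $\lceil\eps|b|\rceil$.
A member of $\mathcal F$ containing its endpoints contains this arc or the complementary one, and hence contains $b$.
Thus $A$ is convex.
If $b\not\subset A$, take a member containing the endpoints of the arc $A\cap b$.
\end{proof}

Write $\hull(S)$ for the smallest $\theta$-convex set containing $S$.
The \textit{piece} of a cell $b$ is $Q_b=\hull(b)$.
A subgraph is \textit{full} if it contains the piece of each of its cells.
Every $\theta$-convex set is full.

The next lemma builds hulls by adjoining pieces in a careful order.
We state it for a general metric because we shall apply it to a second one in Section 4.

Let $Z$ be full and convex with $f_Z\le\eps/2$, possibly $Z=X$.
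Let $A\subset Z$ be finite and connected, and let $\mathcal B$ be the set of cells contained in $Z$ but not in $A$.
A \textit{gauge} consists of a metric $D$ on $Z$, a size function $s:\mathcal B\to(0,\infty)$ and a number $T>0$.
We require that the cells of size at most $T$ have bounded length, and that for $b,b'\in\mathcal B$ with $s(b)\le T$:
\begin{itemize}
\item[(G1)] $Q_b$ is finite and $\diam_DQ_b\le s(b)$;
\item[(G2)] $\diam_D(Q_b\cap b')\le\theta^3s(b')$ if $b\ne b'$ and $s(b)\le16s(b')$;
\item[(G3)] arcs of $b'$ of length at least $\theta|b'|/8$ have $D$-diameter at least $\theta s(b')/16$.
\end{itemize}

\begin{lemma}\label{closing}
Suppose we have a gauge, and $f_A\le\eps/4$ on $\mathcal B$.
Then we can adjoin to $A$ finitely many pieces $Q_b$ with $s(b)\le T$, one at a time and passing through convex sets, so that:
\begin{enumerate}
\item[(i)] The final set $A'$ lies within $D$-distance $2T$ of $A$. At each stage, every new cell lies in an adjoined piece and has size at most $T$.
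\item[(ii)] For $b\in\mathcal B$ we have $f_{A'}(b)<\theta$ if $s(b)\le T$, and $f_{A'}(b)\le f_A(b)+\theta/4$ otherwise.
\item[(iii)] When $Q_b$ is adjoined, the current set meets $b$, and it has $f(b)\le\max(f_A(b),3\theta)+\theta$ and $f(b')\le3\theta$ whenever $s(b')\le s(b)/16$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $b\in\mathcal B$ has level $j\ge0$ if $16^{-j-1}T<s(b)\le16^{-j}T$.
In our applications $s$ takes finitely many values below $T$, and we include this among the requirements on a gauge.
Let $J$ be the largest level.
A \textit{step of level $j$} adjoins $Q_b$ for every $b$ of level $j$ which has $f(b)\ge\theta/2$ at the start of the step.
We perform steps in the order given by the word $W_0$, where
\[W_J=(J),\qquad W_j=W_{j+1}\,(j)\,W_{j+1}.\]
All the sets obtained lie in $Z$, since $Z$ is full.

Suppose that the set $B$ at the start of a step has $f_B\le\eps/2$.
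Any two vertices of a set occurring during this step lie in the union of $B$ and two new pieces, which is convex.
By Lemma \ref{calculus} the set is convex, and its new cells lie in new pieces.
By (G2) and (G3) these cells have size at most $T$.
Its intersection with any other cell $b'$ is covered by $B\cap b'$ and two sets $Q_b\cap b'$.
In particular one step raises $f$ by less than $2\theta$.

Let $b'$ have level $i$, or let $s(b')>T$ and $i=0$.
A copy of $W_i$ contains $2^k$ steps of level $i+k$.
For $b\ne b'$ of that level, (G1) and (G2) give
\[\diam_D(Q_b\cap b')\le\min(16^{1-k},\theta^3)s(b')\le4^{1-k}\theta^{3/2}s(b').\]
So, as long as $b'$ is not contained in the set, each of the at most two arcs of $b'$ gained during a copy of $W_i$ has $D$-diameter at most
\[\sum_{k\ge0}2^{k+1}4^{1-k}\theta^{3/2}s(b')=16\theta^{3/2}s(b')<\theta s(b')/16 .\]
By (G3), $f(b')$ rises by at most $\theta/4$ during the copy.

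If $b'$ has level $i$, then either it is contained in the set after the step of level $i$, or $f(b')<\theta/2$ before that step.
So $f(b')<\theta$ at the end of each copy of $W_i$.
Consecutive copies are separated by a single step.
Hence $f(b')\le\max(f_A(b'),3\theta)+\theta/4\le\eps/2$ throughout.
Cells outside $Z$ have $f\le f_Z$, so our supposition on $B$ holds by induction.

A step of level $j$ immediately follows a copy of $W_i$ for every $i>j$, and $W_0$ ends with a copy of every $W_i$.
This proves (ii) and (iii).
Finally, $A'$ lies within $\sum_j2^j16^{-j}T\le2T$ of $A$.
\end{proof}

Call a cell $b$ \textit{thin} if every vertex of $Q_b$ lies in a $\theta$-convex set of diameter at most $\sigma|b|$ which meets $b$, and every other cell in $Q_b$ has length at most $|b|/\sqrt n$.
A subgraph $\gamma$ \textit{follows} $b$ if $\diam(\gamma\cap Q_b)\ge\tau|b|$.

\begin{lemma}\label{thin}
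\begin{enumerate}
\item[(i)] If $b$ is thin, $A$ is convex with $f_A\le\eps/2$, and $b\not\subset A$, then $\diam(A\cap Q_b)\le(f_A(b)+\theta)|b|$.
\item[(ii)] If $b$ is thin, $b'\ne b$, and $Q_b$ contains an arc of $b'$ of length at least $\theta^7|b'|$, then $|b'|\le C\sigma|b|$.
\item[(iii)] Let $\gamma$ be a geodesic, a cell, or an arc of at most half a cell. Let $\mathcal C$ be a family of thin cells, and let $H$ be the union of $\gamma$ and the pieces of those cells of $\mathcal C$ which $\gamma$ follows. Then $f_H<3\tau$ on $\mathcal C$, and each cell of $\mathcal C$ in $H$ lies in one of these pieces.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take two vertices of $A\cap Q_b$ and adjoin to $A$ the two small sets given by thinness.
The union is convex and meets $b$ in an arc of length at most $(f_A(b)+4\sigma)|b|$.
So the two vertices are within $(f_A(b)+6\sigma)|b|$ of each other.

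For (ii), use Proposition \ref{input}(iii) with $\eta=\theta^7/2$.
Either $\sigma|b|>\eta'|b'|$, or $\eta|b'|\le3|b|/n$.

For (iii), note that $\gamma$ meets every convex set in a connected set.
Suppose $b\in\mathcal C$ lies in none of the pieces, but has an arc of length $\lceil3\tau|b|\rceil$ in $H$.
Its endpoints $z,z'$ lie in sets $K,K'$, each of which is one of the pieces or a vertex of $\gamma$.
These sets are disjoint, since otherwise $K\cup K'$ would be a $2\theta$-convex set containing $z$ and $z'$ but not $b$.
The set $K\cup Q_b\cup K'$ is convex, so $\gamma$ passes from $K$ to $K'$ inside it.
Hence $\gamma$ meets both $K\cap Q_b$ and $K'\cap Q_b$.
By (i),
\[\diam(\gamma\cap Q_b)\ge d(z,z')-4\theta|b|\ge\tau|b|.\]
So $\gamma$ follows $b$, a contradiction.
\end{proof}

If all cells of length at most $T$ are thin, then $D=d$ and $s(b)=|b|$ form a gauge, by Lemma \ref{thin}(ii) and Proposition \ref{input}(i).
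We call it the \textit{word gauge}.

\begin{proposition}\label{allthin}
Every cell is thin, and $\diam\hull(x,y)\le Cd(x,y)$ for all $x,y\in X$.
\end{proposition}

\begin{proof}
Let $c$ be a cell, and assume by induction that the family $\mathcal C$ of shorter cells consists of thin cells.

First let $\gamma$ be a geodesic of length $l$, with $T=20l/(\tau\theta)<|c|$.
The set $H$ of Lemma \ref{thin}(iii) has diameter at most $3l/\tau$, so it contains no arc of length $\theta|b|/2$ of a cell with $|b|>T$.
Lemma \ref{closing} with the word gauge puts $H$ in a $\theta$-convex set of diameter at most $Cl$.

Next let $\gamma=c$.
If $c$ follows $b\in\mathcal C$, then thinness of $b$ and Proposition \ref{input}(iii) give
\begin{equation}\label{period}
\tau|b|\le\diam(c\cap Q_b)\le4|c|/n .
\end{equation}
Thus $H$ lies within $C|c|/n$ of $c$.
Put $T=|c|/\sqrt n$.
By Proposition \ref{input}(iii) again, $H$ contains no arc of length $\theta|b|/2$ of a cell $b\ne c$ with $|b|>T$.
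Lemma \ref{closing} now gives a $\theta$-convex set which contains $c$, lies within $3T$ of $c$, and contains no other cell longer than $T$.
It contains $Q_c$.
By the previous paragraph, a geodesic of length at most $3T$ has a hull of diameter at most $\sigma|c|$.
So $c$ is thin.
Once the induction is complete, the argument for geodesics applies to every $l$.
\end{proof}

A \textit{taut path} $\gamma$ is either a geodesic or an arc of a cell $c$ of length at most $\eps|c|/8$.
Let $H(\gamma)$ be the set in Lemma \ref{thin}(iii), where $\mathcal C$ consists of all cells in the first case and of the cells shorter than $c$ in the second.
In the second case $H(\gamma)\subset Q_c$ by Lemma \ref{thin}(i), and $f_{H(\gamma)}(c)\le|\gamma|/|c|+o(1)$ by \eqref{period}.
In both cases $H(\gamma)$ is full and convex, with $f<3\tau$ on all cells other than $c$.

Consider the edges of $\gamma$ together with the pieces used to form $H(\gamma)$.
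The maximal ones under inclusion are the \textit{blocks} of $\gamma$.

\begin{lemma}\label{blocks}
The blocks can be ordered along $\gamma$ as $K_1,\dots,K_r$ so that only consecutive blocks meet.
Each union of consecutive blocks is $H(\gamma')$ for a subpath $\gamma'$.
If $K_i=Q_b$ and $\gamma\cap K_i$ runs from $z$ to $z'$, then $d(z,z')\ge\tau|b|/2$, and
\[K_{i-1}\cap K_i\subset P_i^-:=Q_b\cap B(z,2\theta|b|),\qquad K_i\cap K_{i+1}\subset P_i^+:=Q_b\cap B(z',2\theta|b|).\]
\end{lemma}

When $K_i$ is an edge we let $P_i^-$ and $P_i^+$ be its endpoints.

\begin{proof}
Each block meets $\gamma$ in an interval.
By Lemma \ref{thin}(i), a piece which meets $Q_b$ in a set of diameter more than $2\theta|b|$ contains $Q_b$.
So none of these intervals contains another, and we order them along $\gamma$.
Consecutive intervals meet, which gives the two inclusions.
The bound on $d(z,z')$ comes from Proposition \ref{input}(i).

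If two blocks meet, their union is convex, so their intervals meet.
If this happened for $K_h$ and $K_j$ with $h<i<j$, then $K_i$ would be a piece $Q_b$ whose interval is covered by $K_h$ and $K_j$, and $d(z,z')\le4\theta|b|$.
This is impossible.

Finally, let $\gamma'$ be the union of the intervals of $K_i,\dots,K_j$.
A piece used in $H(\gamma')$ lies in some block.
If that block precedes $K_i$, then the piece meets $\gamma'$ inside $K_i$, and so lies in $K_i$.
The case of a block after $K_j$ is the same.
\end{proof}

We end the section with a bound on the size of a hull.

\begin{lemma}\label{count}
There is a constant $C_m$, depending on $m$ and $\tau$, such that $\hull(x,y)$ has at most $\exp(C_m\log^2D)$ vertices whenever $d(x,y)\le D$ and $D\ge2$.
\end{lemma}

\begin{proof}
We also apply the results above with $\tau'=\theta/10$ in place of $\tau$, and mark the resulting objects with a prime.
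By Proposition \ref{allthin} there is a constant $M\ge8$ such that every ball $B(s,\rho/M)$ lies in a $2\theta'$-convex subset $B'_s$ of $B(s,\rho/4)$: take the union of the sets $\hull'(s,z)$ over $z$ in the ball.

Let $Q=\hull(x,y)$.
Let $N(\rho)$ be the least number such that, for every vertex $p$, the set $Q\cap B(p,\rho)$ is covered by $N(\rho)$ balls of radius $\rho/M$.
We claim that $N(\rho/2)\le C(N(\rho)+2)$ for integers $\rho\ge8M$.

Take such a cover, and let $S$ consist of the centres of the balls meeting the sphere of radius $\rho$ about $p$.
Let $A$ be the union of $p$, the sets $H'([p,s])\cup B'_s$ for $s\in S$, and the sets $H'([p,s])$ for $s\in\{x,y\}\cap B(p,\rho)$.
Here $[p,s]$ is a geodesic.
By Lemma \ref{calculus}, $A$ is $\theta$-convex.

Let $A^+$ be the union of $A$ and the subgraph spanned by the vertices of $Q$ at distance at least $\rho$ from $p$.
It contains a geodesic from $x$ to $y$.
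Suppose a cell $b\subset Q$ has an arc of length at least $\theta|b|$ in $A^+$, and $b\not\subset A$.
The set $b\setminus A$ is connected and misses the sphere.
If it lay inside the sphere, the arc would lie in $A$, forcing $b\subset A$.
So it lies outside, and $b\subset A^+$.
Since $Q$ is obtained from a geodesic by repeatedly adjoining such cells, $Q\subset A^+$.

Therefore $Q\cap B(p,\rho/2)$ is covered by $N(\rho)+2$ sets $H'([p,s])$ with $d(p,s)\le2\rho$.
By Lemma \ref{blocks}, each has at most $C$ blocks of diameter more than $\rho/(4M)$.
Each of those lies within $\rho/(4M)$ of a cycle of length at most $2\rho/\tau'$.
So $H'([p,s])$ is covered by $C$ balls of radius $\rho/(2M)$, which proves the claim.

Start with a power of two $\rho_0$ comparable to, and at least, $M\diam Q$, so that $N(\rho_0)=1$.
Then $N(2^{-j}\rho_0)\le C^j$, and $Q$ is covered by $C^{j^2}$ balls of radius $2^{-j}\rho_0$.
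Stop when this radius drops below $8M$.
\end{proof}

\section{Extending inner products across cells}

From now on $\tau=\eps/1000$.
In this section we construct a $G$-invariant inner product on $V(X)$.
We write $\ell(x,y)=\|\delta_x-\delta_y\|^2$ wherever the inner product is defined.

Here is the idea.
In a tree we may declare the edges orthonormal, and then $\ell=d$.
On a cycle with $N$ edges this is impossible, as the oriented edges sum to zero.
But we can keep edges at most $k$ steps apart orthonormal, and give all other pairs the inner product $-1/(N-2k-1)$.
For $k\ll N$ this is positive semidefinite and kills only the sum of the edges, and the change is invisible on short arcs.
We shall do the same on each piece, in order of length.

To assemble the pieces we add energies, as in the positive definite completion of matrices with a chordal pattern \cite{GJSW84}.
Given quadratic forms $J_b$ on $\mathbb R^{Q_b}/\mathbb R$, define for a finite full subgraph $A$
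\[E_A(g)=\sum_{\text{edges }xy\text{ of }A}(g(x)-g(y))^2+\sum_{b\subset A}J_b(g|_{Q_b}).\]

\begin{proposition}\label{extension}
There is a $G$-equivariant choice of forms $J_c$ and numbers $\lambda(c)\ge|c|^{3/4}/\tau$ such that each $E_{Q_c}$ is an energy with the following properties.
\begin{itemize}
\item[(E1)] Let $P\subset Q_c$ be full and convex, with $c\not\subset P$, $f_P(c)\le11\tau$, and $f_P\le3\theta$ on all other cells. Then $E_P$ is the trace of $E_{Q_c}$.
\item[(E2)] Let $P\subset Q_c$ have diameter at most $4\theta|c|$, and let $u\in V(P)$. Then
\[|\ip u{\delta_z-\delta_{z'}}|\le30\sqrt{\theta\lambda(c)}\,\|u\|\qquad(z,z'\in Q_c).\]
If $P'$ is another such set, at distance at least $\tau|c|/3$ from $P$, then $|\ip u{u'}|\le30\theta\|u\|\|u'\|$ for $u'\in V(P')$.
\item[(E3)] For $z,z'\in Q_c$,
\[\frac{d(z,z')}{10|c|}-\theta^8\le\frac{\ell(z,z')}{\lambda(c)}\le\frac{10\,d(z,z')}{|c|}+\theta^8.\]
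\end{itemize}
\end{proposition}

The proof is by induction.
Assume that the proposition holds for the cells of length less than $L$.
We first draw some consequences, and then treat a cell of length $L$.

\subsection{Gluing along convex sets}

Call a finite full convex set $A$ \textit{admissible} if all its cells are shorter than $L$, $f_A\le\eps/2$, and $f_A(b)\le10\tau$ whenever $|b|<L$.
Non-empty intersections of admissible sets are admissible.

\begin{lemma}\label{markov}
If $A\subset W$ are admissible, then $E_W$ is an energy with trace $E_A$.
If $A$, $B$ and $A\cup B$ are admissible, then the orthogonal projection of $V(A\cup B)$ onto $V(A)$ maps $V(B)$ into $V(A\cap B)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{closing} to $A$, with $Z=W$, the word gauge, and $T$ at least the length of every cell in $W$.
When $Q_b$ is adjoined to the current set $B$, the intersection $P=B\cap Q_b$ satisfies the hypotheses of (E1), by Lemma \ref{closing}(iii) and thinness.
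Each cell of $B\cup Q_b$ lies in $B$ or in $Q_b$, so
\[E_{B\cup Q_b}=E_B+(E_{Q_b}-E_P).\]
For given values on $P$, the bracket has minimum zero, attained at a unique extension to $Q_b$.
If the final set is not $W$, adjoin an edge of $W$ leaving it.
This adds one new vertex and one square to the form, and we may apply Lemma \ref{closing} again.
Eventually we reach $W$.
So for each $g\in\mathbb R^A$ the minimum of $E_W$ over extensions of $g$ is $E_A(g)$, and is attained once.
Taking for $A$ a single vertex shows that $E_W$ is an energy.

For the second statement, let $v\in V(B)$ and let $g$ minimize $\frac12E_{A\cup B}(g)-v(g)$, so that $\ip uv=u(g)$ for all $u$.
Since $E_{A\cup B}=E_A+E_B-E_{A\cap B}$, the function $g|_A$ minimizes $E_A$ given its values on $A\cap B$.
Hence the functional $v'=E_A(g|_A,\cdot)$ belongs to $V(A\cap B)$, and $\ip uv=\ip u{v'}$ for $u\in V(A)$.
\end{proof}

Thus two vectors supported in a common admissible set have a well defined inner product.

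\begin{lemma}\label{chain}
Let $\gamma$ be a taut path from $x$ to $y$ with $H(\gamma)$ admissible.
Put $w_0=x$, let $w_i$ be the last vertex of $\gamma\cap K_i$, and let $u_i=\delta_{w_{i-1}}-\delta_{w_i}$.
\begin{enumerate}
\item[(i)] If $i<j$, $u\in V(K_1\cup\dots\cup K_i)$ and $v\in V(K_j\cup\dots\cup K_r)$, then $|\ip uv|\le20^{-(j-i-1)}\|u\|\|v\|$.
\item[(ii)] We have $\ell(z,z')\le C\|u_i\|^2$ for $z,z'\in K_i$, and
\[\ell(x,y)\ge\tfrac12\sum_i\|u_i\|^2\ge\tfrac1{80}\,d(x,y)^{3/4}.\]
\item[(iii)] The projection of $\delta_x-\delta_y$ onto $V(P_r^+)$ has norm at most $\frac14\|\delta_x-\delta_y\|$.
\end{enumerate}
Part \textup{(i)} remains true if we enlarge the two unions by disjoint sets $Y\ni x$ and $Y'\ni y$, provided $Y$ misses the blocks after $K_i$, $Y'$ misses the blocks before $K_j$, and all unions of consecutive terms of $Y,K_1,\dots,K_r,Y'$ are admissible.
\end{lemma}

\begin{proof}
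If $K_h$ is an edge then $\|u_h\|=1$ and $V(P_h^\pm)=0$.
If $K_h=Q_b$, then $d(w_{h-1},w_h)$ and $d(P_h^-,P_h^+)$ are at least $\tau|b|/3$, and (E3) gives
\[\|u_h\|^2\ge\tau\lambda(b)/40\ge|b|^{3/4}/40\ge d(w_{h-1},w_h)^{3/4}/40 .\]
The first claim of (ii) follows from this and (E3).
By (E2) and the choice of $\theta$, projection onto $V(P_h^+)$ shrinks both $u_h$ and every vector of $V(P_h^-)$ by a factor of at least $20$.

Suppose $u$ is supported in the blocks before $K_h$, and $v$ is supported in the blocks after $K_h$ or in $P_h^+$.
By Lemma \ref{markov}, $\ip uv$ is unchanged if we project $u$ first onto $V(K_{h-1}\cap K_h)\subset V(P_h^-)$ and then onto $V(P_h^+)$.
In the same way $u_h$ may be replaced by its projection onto $V(P_h^+)$.
Repeating this block by block proves (i), with or without $Y$ and $Y'$, and also gives
\[|\ip{u_i}{u_j}|\le20^{-|i-j|}\|u_i\|\|u_j\|.\]
This implies (ii).
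It also bounds the norm in (iii) by $\sum_i20^{-(r-i+1)}\|u_i\|$, and (iii) follows from (ii) and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Closing up a cell}

\begin{proof}[Proof of Proposition \ref{extension}]
Let $c$ be a cell of length $L$.
Divide it into $n$ consecutive arcs of length $|c|/n$, which we call its periods.
The \textit{increment} over an oriented arc from $z$ to $z'$ is $\delta_z-\delta_{z'}$.

\smallskip\noindent\textit{Step 1: local parts of $Q_c$.}
For each vertex of $Q_c$ fix a small set as in the definition of thinness, and intersect it with $Q_c$.
Let $I$ be an arc of $c$ of length at most $\eps|c|/8$.
Adjoin to $H(I)$ those small sets which meet $I$, and apply Lemma \ref{closing} with $Z=Q_c$, the word gauge, and $T=|c|/\sqrt n$.
We obtain an admissible set $Y(I)\subset Q_c$ which lies within $2\sigma|c|$ of $I$ and has $f<\theta$ on all cells except $c$.
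It contains every vertex whose small set meets $I$.

Suppose $I$ and $I'$ lie in a common arc of length at most $\eps|c|/8$, with a gap of length at least $\sqrt\sigma|c|$ between them.
By \eqref{period}, each block of the gap covers at most eight periods.
So Lemma \ref{chain}(i) gives
\begin{equation}\label{mixing}
|\ip u{u'}|\le o(1)\|u\|\|u'\|\qquad\big(u\in V(Y(I)),\ u'\in V(Y(I'))\big).
\end{equation}

\smallskip\noindent\textit{Step 2: the number $\lambda(c)$.}
Let $v_0$ be the largest value of $\ell$ on the endpoints of an arc of $c$ of length at most $|c|/n$.
By Lemma \ref{chain}(ii), $v_0\ge(|c|/2n)^{3/4}/80$.
The inner product $a_j$ of the increments over two periods $j$ steps apart depends only on $j$, by equivariance.
By Lemma \ref{chain}(i), $|a_j|\le C2^{-|j|/8}v_0$.
Put $v=\sum_{|j|\le\eps n/10}a_j$.
If two arcs consist of whole periods, lie in a common arc of at most $\eps n/10$ periods, and share $j$ periods, then their increments have inner product
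\begin{equation}\label{drift}
jv+O(v_0).
\end{equation}

An arc of $j$ periods contains $j-1$ rotated copies of an arc realizing $v_0$, and each block meets at most ten of these copies.
Split the increment over a copy into its parts in the blocks.
By Lemma \ref{chain}(i) and (ii), $v_0\le C\sum\|u_i\|^2$, where the sum is over the blocks meeting that copy.
So the increment over $j$ periods has squared norm at least $(j-1)v_0/C$.
Comparing with \eqref{drift} for a large fixed $j$, we get $v\ge v_0/C$.

Define $\lambda=\lambda(c)=nv$.
Then $v_0\le C\lambda/n$, and $\lambda\ge n^{1/4}|c|^{3/4}/C\ge|c|^{3/4}/\tau$.

\smallskip\noindent\textit{Step 3: the inner product.}
Let $N=\lceil1/\theta\rceil$ and $k=\lceil30\tau N\rceil$.
Divide $c$ into arcs $I_i$, $i\in\mathbb Z/N$, each consisting of $n/N+O(1)$ periods.
Put $Y_i=Y(I_i)$ and $S_i=Y_{i-1}\cap Y_i$.
The $Y_i$ cover the vertices of $Q_c$, only consecutive ones meet, and $S_i$ lies within $C\sigma|c|$ of the first vertex of $I_i$.

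A \textit{window} is a union of at most $k$ consecutive sets $Y_i$.
Windows are admissible, since a cell of $Q_c$ other than $c$ meets at most two of the $Y_i$.
Every subset of $Q_c$ of diameter at most $12\tau|c|$ lies in a window.

Let $U_i$ be the orthogonal complement of $V(S_i)+V(S_{i+1})$ in $V(Y_i)$, and form the vector space
\[\widetilde V=\bigoplus_iV_i,\qquad V_i=V(S_i)\oplus U_i .\]
We regard $V(Y_i)$ as a subspace of $V_i\oplus V_{i+1}$.
Let $x_i\in V(Y_i)$ be the increment over $I_i$, and let $\omega=\sum x_i$.
The summation map $\widetilde V\to V(Q_c)$ is onto and kills $\omega$.
We have $\omega\ne0$, because $x_i\notin V(S_i)+V(S_{i+1})$.
Also $\dim\widetilde V=\sum(\#Y_i-\#S_i)=\#Q_c$, counting vertices.
So $V(Q_c)=\widetilde V/\mathbb R\omega$.

Define a form $\ip\cdot\cdot_0$ on $\widetilde V$ as follows.
Each $U_i$ keeps its inner product and is orthogonal to all other summands.
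Between $V(S_i)$ and $V(S_j)$ we use the existing inner product if the cyclic distance from $i$ to $j$ is at most $k$, and zero otherwise.
By Lemma \ref{markov}, this agrees with the existing inner product on each window.
By \eqref{mixing} the spaces $V_i$ are orthogonal up to $o(1)$.
Since $N$ does not depend on $n$, the form is positive definite.

The increment over any subarc of $I_i$ is within $o(\sqrt\lambda)$ of $U_i$.
Indeed, its parts within $2\sqrt\sigma|c|$ of the ends of $I_i$ have norm $o(\sqrt\lambda)$ by \eqref{drift}, and the rest is almost orthogonal to $V(S_i)$ and $V(S_{i+1})$ by \eqref{mixing}.
Let $\varphi_i(u)$ be the inner product of $\omega$ with the component of $u$ in $V_i$.
It follows that
\[\varphi_i(u)=\ip{x_i}u_0+o(\sqrt\lambda)\|u\|_0,\qquad \mu_i:=\varphi_i(\omega)=(1+o(1))\lambda/N .\]

Call $i$ and $j$ \textit{far} if their cyclic distance exceeds $k$.
Let $p_{ij}=1/(N-2k-1)$ for far pairs and $p_{ij}=0$ otherwise.
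The matrix $p$ fixes the constants.
On their orthogonal complement it has norm at most $(2k+1)/(N-2k-1)\le1/2$.
The graph of far pairs is connected and not bipartite, so the row sums of a symmetric matrix supported on far pairs can be prescribed arbitrarily.
Hence there is such a matrix $q$ with $\sum_jq_{ij}=\mu_i$ and $q_{ij}=(p_{ij}+o(1))\lambda/N$.
Define
\[\ip u{u'}=\ip u{u'}_0-\sum_{i,j}\frac{q_{ij}}{\mu_i\mu_j}\,\varphi_i(u)\varphi_j(u').\]
Since $\sum_j\varphi_j=\ip\omega\cdot_0$, we have $\ip\omega\cdot=0$ exactly.
With $e_i=x_i/\|x_i\|_0$,
\begin{equation}\label{model}
\ip u{u'}=\ip u{u'}_0-\sum_{i,j}p_{ij}\ip u{e_i}_0\ip{u'}{e_j}_0+o(1)\|u\|_0\|u'\|_0 .
\end{equation}
So $\frac13\|u\|_0^2\le\|u\|^2\le2\|u\|_0^2$ when $\ip u\omega_0=0$, and we have an inner product on $V(Q_c)$.

The correction vanishes on each window, since a window involves no far pair of indices.
A set $P$ as in (E1) is admissible, and lies in a window by Lemma \ref{thin}(i).
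So (E1) follows from Lemma \ref{markov}.

\smallskip\noindent\textit{Step 4: every vertex of $Q_c$ is close to $c$.}
For vertices of $Q_c$, and cells $b\ne c$ in $Q_c$, put
\[D(z,z')=\sqrt{\frac{\ell(z,z')}\lambda}+\frac{d(z,z')}{|c|},\qquad s(b)=4\sqrt{\frac{\lambda(b)}\lambda}+\frac{|b|}{|c|}.\]
Each $Q_b$ lies in a window, so (E3) holds on it.
This gives (G1) and (G3).
It also gives (G2) when $Q_b\cap b'$ has length less than $\theta^7|b'|$.
Otherwise $|b'|\le C\sigma|b|$ by Lemma \ref{thin}(ii).
Apply (E3) in both $Q_{b'}$ and $Q_b$ to two vertices of $Q_b\cap b'$ at distance at least $\theta^7|b'|/2$.
We get $\theta^7\lambda(b')/30\le2\theta^8\lambda(b)$.
So $s(b')<s(b)/16$, and (G2) asks nothing in this case.

Let $H$ be the union of $c$ and the pieces of the shorter cells which $c$ follows.
For these cells \eqref{period} and (E3) give $|b|\le C|c|/n$ and $\lambda(b)\le Cv_0\le C\lambda/n$.
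So $H$ lies within $D$-distance $o(1)$ of $c$.
By \eqref{drift}, two vertices of $H$ at distance at most $|c|/\sqrt n$ are then at $D$-distance $o(1)$.
Thus, by (G3), there is a $T=o(1)$ such that every cell $b\subset Q_c$ with $f_H(b)\ge\theta/2$ has $s(b)\le T$.

Apply Lemma \ref{closing} to $H$ with this gauge and $Z=Q_c$.
The result is $\theta$-convex and contains $c$, so it is $Q_c$.
Therefore every vertex of $Q_c$ is within $D$-distance $o(1)$ of an endpoint of a period.

\smallskip\noindent\textit{Step 5: conclusion.}
By Step 4, it is enough to check (E3) and the first part of (E2), with room to spare, when $z$ and $z'$ are endpoints of periods.
Suppose the shorter arc between them has length $t|c|$, so that $t/2\le d(z,z')/|c|\le t\le1/2$.
Lift its increment to $x\in\widetilde V$ by splitting the arc among the $I_i$.
By \eqref{drift}, after orienting the arc positively,
\[\|x\|_0^2=(t+o(1))\lambda,\qquad\ip x\omega_0=(t+o(1))\lambda,\qquad\|\omega\|_0^2=(1+o(1))\lambda .\]
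So the squared distance from $x$ to $\mathbb R\omega$ in $\|\cdot\|_0$ is $(t(1-t)+o(1))\lambda$.
Hence $t/6-o(1)\le\ell(z,z')/\lambda\le2t+o(1)$, which gives (E3).

If $P$ is as in (E2), then $V(P)$ lies in a sum of $13$ consecutive spaces $V_i$.
Each component of $x$ has norm at most $(1+o(1))\sqrt{\lambda/N}$.
So \eqref{model} gives $|\ip ux|\le8\sqrt{\theta\lambda}\|u\|$.
The sets of indices for $P$ and $P'$ are disjoint and $p_{ij}\le2\theta$, so \eqref{model} also gives $|\ip u{u'}|\le(26\theta+o(1))\|u\|\|u'\|$.
This proves (E2).

Finally, average the inner product over the stabilizer of $c$, which is finite.
This preserves (E1) and (E3), and it preserves (E2) by the Cauchy--Schwarz inequality.
Choose $J_c$ so that $E_{Q_c}$ is the corresponding energy, and transport $J_c$ and $\lambda(c)$ to the orbit of $c$.
Cells of the same length do not interact, since none lies in the piece of another.
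Every error term above was bounded using only the constants in (E1)--(E3), so one lower bound on $n$ serves for all $L$.
\end{proof}

We now take $L=\infty$ in the definition of admissibility.
Every finite set lies in an admissible set, namely a union of hulls of geodesics issuing from one vertex.
So we have a $G$-invariant inner product on $V(X)$.
Lemmas \ref{markov} and \ref{chain} hold for it, and in particular
\begin{equation}\label{growth}
\ell(x,y)\ge d(x,y)^{3/4}/80 .
\end{equation}

\section{The main theorem}

By Schoenberg's theorem, $e^{-t\ell}$ is positive definite for $t>0$.
It remains to approximate it in cb-norm by finitely supported functions.
As in \cite{Oz08}, we decompose a kernel according to where two routes to a base point come together.
The first lemma says that the two halves of the resulting path are nearly orthogonal.

\begin{lemma}\label{entry}
Let $\gamma$ be a geodesic from $x$ to $w$, and let $u=\delta_x-\delta_w$.
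There is a vector $u'$, depending only on $\gamma$, with $\|u'\|\le\frac14\|u\|$ and the following property.
If $A$ is a finite $\theta$-convex set with $A\cap\gamma=\{w\}$, then $\ip uv=\ip{u'}v$ for all $v\in V(A)$.
\end{lemma}

\begin{proof}
We may assume $x\ne w$.
Let $u'$ be the projection of $u$ onto $V(P_r^+)$, which has the stated norm by Lemma \ref{chain}(iii).
If a block $K$ meets $A$, then $K\cup A$ is convex and so contains the part of $\gamma$ from $K$ to $w$.
No edge of $\gamma$ lies in $A$, so $w\in K$ and $K=K_r$.
Since $K_r\not\subset A$, Lemma \ref{thin}(i) gives $H(\gamma)\cap A\subset P_r^+$.
Thus $u-u'$ belongs to $V(H(\gamma))$ and is orthogonal to $V(H(\gamma)\cap A)$.
By Lemma \ref{markov} it is orthogonal to $V(A)$.
\end{proof}

For $t>0$, let $\Omega_t=\{z\in\mathbb C:\operatorname{Re}z\ge t,\ |z|\le2\operatorname{Re}z\}$.
In the next two lemmas $Y\subset X$ is a set of vertices of diameter at most $D$, where $D$ is large, and $R=\sqrt D$.
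Fix $p\in Y$.
For each $x\in Y$, fix a geodesic $\gamma_x$ from $x$ to $p$ and put $A_x=\hull(x,p)$.
Let $M(D)=\exp(C_m\log^2D)$ be the bound of Lemma \ref{count}.

\begin{lemma}\label{nearfar}
For $z\in\Omega_t$ we can write $e^{-z\ell}=\phi+\psi$ on $Y\times Y$, where $\phi(x,y)=0$ if $d(x,y)>2R$, and
\[\cb\psi\le a(D):=2(2m+1)M(D)\exp(-tR^{3/4}/160).\]
\end{lemma}

\begin{proof}
Our indices are the vertices $w$ and the directed edges $(w^-,w)$ of $X$.
Let $\mathcal I(x)$ consist of the vertex $x$ and the edges of $\gamma_x$.
Let $\mathcal J(y)$ consist of the vertices of $A_y$ and the edges with $w^-\notin A_y$ and $w\in A_y$.
Both sets have at most $(2m+1)M(D)$ elements.
Since $\gamma_x\cap A_y$ is a terminal segment of $\gamma_x$, they share exactly one index, and its vertex $w$ is the first point of $\gamma_x$ in $A_y$.

For this index put $u=\delta_x-\delta_w$ and $v=\delta_w-\delta_y$.
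By Lemma \ref{entry},
\[e^{-z\ell(x,y)}=e^{-z\|u\|^2}e^{-z\|v\|^2}\sum_{j\ge0}\frac{(-2z)^j}{j!}\big\langle(2u')^{\otimes j},(v/2)^{\otimes j}\big\rangle .\]
Split each coefficient $(-2z)^j/j!$ into two factors of equal modulus.
The right side becomes an inner product $\ip{\alpha_\iota(x)}{\beta_\iota(y)}$ in the complex Fock space over $V(X)$.
Here $\alpha_\iota(x)$ depends only on $x$ and the index $\iota\in\mathcal I(x)$, and $\beta_\iota(y)$ only on $y$ and $\iota\in\mathcal J(y)$.
We have
\[\|\alpha_\iota(x)\|=\exp\big(-\operatorname{Re}z\,\|u\|^2+4|z|\|u'\|^2\big)\le e^{-t\ell(x,w)/2},\]
and likewise $\|\beta_\iota(y)\|\le e^{-t\ell(w,y)/2}$.

Take direct sums over $\iota$.
Let $\phi$ be the part in which both $d(x,w)$ and $d(w,y)$ are at most $R$.
The remainder is the sum of the part with $d(x,w)>R$ and the part with $d(x,w)\le R<d(w,y)$.
By \eqref{growth}, each has norm at most $a(D)/2$.
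\end{proof}

To handle $\phi$ we pass to smaller sets.
We use the random partitions of Calinescu, Karloff and Rabani \cite{CKR05}, estimated in the manner of Mendel and Naor \cite{MN07}.

\begin{lemma}\label{partition}
There is a random partition of $Y$ into sets of diameter at most $D/2$ such that, for each $x\in Y$, the set $Y\cap B(x,2R)$ lies in one part with probability at least $e^{-b(D)}$, where $b(D)=C\log M(D)/\sqrt D$.
\end{lemma}

\begin{proof}
Let $\kappa(x)$ be the vertex of $\gamma_x$ at distance $\lfloor D/10\rfloor$ from $x$, or $p$ if $\gamma_x$ is shorter than that.
By Proposition \ref{allthin} there is a constant $\nu\le1/10$ such that $\diam\hull(x,y)<\lfloor D/10\rfloor$ when $d(x,y)\le\nu D$.
For such a pair $\gamma_y$ lies in the convex set $\hull(x,y)\cup A_x$, so $\kappa(y)\in A_x$.
Hence the number $n_x(r)$ of values of $\kappa$ on $Y\cap B(x,r)$ is between $1$ and $M(D)$ for $0\le r\le\nu D$.

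Order the values of $\kappa$ uniformly at random.
Independently, let $r=4Rj$ with $j$ uniform in $\{1,\dots,J\}$, where $J=\lfloor\nu D/4R\rfloor-1$.
Label $x$ by the first value which $\kappa$ takes on $Y\cap B(x,r)$, and partition $Y$ by labels.
Each part lies within $D/5$ of its label.

If the first value on $Y\cap B(x,r+2R)$ is already taken on $Y\cap B(x,r-2R)$, then all of $Y\cap B(x,2R)$ has that label.
The probability of this is
\[\frac1J\sum_{j=1}^J\frac{n_x(4Rj-2R)}{n_x(4Rj+2R)}\ge M(D)^{-1/J},\]
by the inequality of arithmetic and geometric means.
\end{proof}

\begin{proposition}\label{sector}
For every $t>0$, $\sup_{z\in\Omega_t}\cb{e^{-z\ell}}<\infty$.
\end{proposition}

\begin{proof}
Let $S(D)$ be the supremum of the norms of the kernels $e^{-z\ell}$, $z\in\Omega_t$, on sets of diameter at most $D$.
It is finite, as such sets have bounded cardinality.

Take $Y$, $\phi$, $\psi$ and the random partition as above.
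Let $\chi(x)$ be the indicator of the event that $Y\cap B(x,2R)$ lies in one part, and write $x\sim y$ when $x$ and $y$ lie in the same part.
Since $\phi$ vanishes at distances greater than $2R$,
\[\phi(x,y)=\mathbb E\Big[\frac{\chi(x)}{\mathbb E\chi(x)}\,1_{x\sim y}\,\phi(x,y)\Big].\]
The kernel $1_{x\sim y}\phi(x,y)$ is block diagonal, and each block has norm at most $S(D/2)+a(D)$.
So for large $D$,
\[S(D)\le e^{b(D)}\big(S(D/2)+a(D)\big)+a(D).\]
Both $\sum_ja(2^j)$ and $\sum_jb(2^j)$ converge.
Hence $S$ is bounded.
\end{proof}

We can now prove the theorem of the introduction.

\begin{theorem}
For every sufficiently large odd $n$ and every $m$, the free Burnside group $B(m,n)$ is weakly amenable with Cowling--Haagerup constant $1$.
\end{theorem}

\begin{proof}
None of our conditions on $n$ involves $m$.
Suppose first that $m\ge2$ is finite.
For $s,t>0$ define the invariant kernel
\[F_{s,t}=e^{-t\ell-s\ell^2}.\]
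By \eqref{growth}, $F_{s,t}(g,e)\le\exp(-s\,d(g,e)^{3/2}/6400)$.
So $F_{s,t}$ is given by a function in $\ell^1(G)$, and is a limit in cb-norm of finitely supported functions.

For $\xi\ge0$ we have
\[e^{-\xi^2}=\frac1{2i\sqrt\pi}\int_{i\mathbb R}e^{w^2/4}e^{-w\xi}\,dw .\]
We may move the contour to the union $\Gamma$ of the rays $\arg w=\pm\pi/3$, because $|e^{w^2/4}|\le e^{-|w|^2/8}$ between the two contours.
So there is a finite complex measure $\mu$ on $\Gamma$, with $\mu(\Gamma)=1$, such that
\[F_{s,t}=\int_\Gamma e^{-(t+\sqrt s\,w)\ell}\,d\mu(w).\]
The points $t+\sqrt s\,w$ lie in the interior of $\Omega_{t/2}$.
There the map $z\mapsto e^{-z\ell}$ is bounded in cb-norm, by Proposition \ref{sector}, and pointwise holomorphic.
By Cauchy's formula it is continuous in cb-norm.
Dominated convergence now gives $\cb{F_{s,t}-e^{-t\ell}}\to0$ as $s\to0$.

Thus $e^{-t\ell}$ is a limit in cb-norm of finitely supported functions.
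It is positive definite, so its cb-norm is $1$, and it tends to $1$ pointwise as $t\to0$.
Hence $\Lambda_{cb}(G)=1$.

For $m\le1$ the group is finite.
For infinite $m$ it is a directed union of free Burnside groups of finite rank, and extending a function by zero from a subgroup preserves its cb-norm.
\end{proof}

\end{document}
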